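\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ee}{\mathbf e}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Kissing primes]{Counting kissing primes in integral Kleinian sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic for tangent pairs of spheres with prime curvatures in bounded integral Kleinian packings of $\R^d$, $d\ge3$, whose residual set has dimension close to $d$. Such packings exist in $\R^3$, and for large $d$ the condition on the dimension always holds.
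\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the joint distribution of the curvatures of two tangent spheres in an integral sphere packing. Our application is an asymptotic formula for the number of \emph{kissing primes}, that is, tangent pairs in which both curvatures are prime.

Sarnak \cite{Sa} showed that a primitive Apollonian circle packing has infinitely many kissing primes, and Fuchs and Sanden \cite{FS} conjectured an asymptotic formula for their number. The expected order is $T^\delta/(\log T)^2$, where $T$ bounds the curvatures and $\delta$ is the dimension of the residual set. Upper bounds of this order are due to Kontorovich and Oh \cite{KO} for circles and to Kim \cite{Kim} for the Apollonian sphere packing in $\R^3$; see \cite{MO} for general orbits. These bounds come from the affine sieve, whose lower bounds reach only almost primes because of the parity problem. The local-global theorems of \cite{BK3,Kon} produce prime curvatures, but use only a sparse part of the packing. We know of no earlier lower bound of the expected order for kissing primes in any packing.

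Our techniques are bilinear forms over thin orbits, introduced by Bourgain and Kontorovich \cite{BK1,BK2}, the decoupling theorem of Bourgain and Demeter \cite{BD} for the light cone, and a second moment estimate for rational planes tangent to the cone. The device of bounding a sum over a thin group of large exponent by a sum over all integer points is also taken from \cite{BK1,BK2}.

Following \cite{KK}, a packing $\cP$ of $\R^d\cup\{\infty\}$ by infinitely many disjoint open balls is \emph{Kleinian} if their union is the domain of discontinuity of a geometrically finite group $\Gamma$. It is \emph{bounded} if one ball contains $\infty$, and \emph{integral} if all curvatures (inverse radii) are integers. Let $N_2^{\cP}(T)$ be the number of tangent pairs with both curvatures in $[1,T]$, and $\pi_2^{\cP}(T)$ the number of kissing primes among them. Let $\mathfrak d(q)$ be the limiting proportion of tangent pairs with both curvatures coprime to $q$, and put
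$$\fS_{\cP}=\lim_{z\to\infty}\Big(\frac{P(z)}{\varphi(P(z))}\Big)^2\mathfrak d(P(z)),$$
where $P(z)$ is the product of the primes below $z$.

We can now state the main theorem.
\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. Let $d\ge3$, and let $\cP$ be a bounded integral Kleinian packing in $\R^d$ which has a tangent pair and satisfies
\begin{equation}\label{hyp}\delta>d-c_0d^{-4}.\end{equation}
Then the limits above exist, $N_2^{\cP}(T)\sim c_{\cP}T^\delta$ with $c_{\cP}>0$, and
$$\pi_2^{\cP}(T)=(\fS_{\cP}+o(1))\frac{N_2^{\cP}(T)}{(\log T)^2}.$$
Moreover $\fS_{\cP}>0$ if and only if, for every $q$, some tangent pair has both curvatures coprime to $q$.
\end{theorem}

The same argument shows that the M\"obius function of one curvature is orthogonal to every bounded function of the other. The case $f=\mu$ is the two-point Chowla conjecture for $\cP$.
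\begin{theorem}\label{chowla}
For $\cP$ as above and any $J>0$, uniformly over functions with $|f|\le1$,
$$\sum\mu(b_1)f(b_2)\ll_J T^\delta(\log T)^{-J}.$$
The sum is over ordered tangent pairs with curvatures $b_1,b_2\in[1,T]$.
\end{theorem}

{\bf Notation:} $n=d+2$ and $\ee(x)=e^{2\pi ix}$. Implied constants may depend on $\cP$, while $c_0,C_1,C_2$ are absolute.

{\bf Outline of the proof}: The curvatures of a tangent pair $w=(w_1,w_2)$ are the values of two linear forms at a vector $v_0$ of the light cone. Cutting group elements in two turns a sum over pairs into sums
$$\sum_{w}\Big|\sum_v\alpha_v f_1(v\cdot w_1)f_2(v\cdot w_2)\Big|,$$
with $v\in\Gamma v_0$ of size $X$, $w$ of size $Y$, and $XY\approx T$. In rank one the vectors $w_1,w_2$ are almost parallel. So for fixed $w$ the two forms take only about $X^2Y$ pairs of values, and we can arrange that this is less than the number $X^\delta$ of vectors $v$.

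We must then bound the mean square of $\widehat\alpha$ on the two-dimensional subtori spanned by the pairs $w$. Decoupling controls $\widehat\alpha$ in $L^{2n/d}$, so it is enough to control the number of subtori through a point in $L^{n/2}$. Proposition \ref{second} gives an essentially sharp bound in $L^2$, and also a small saving in $L^\infty$ away from rational points. These combine to a power saving because $n/2>2$. Near rational points we use congruence counting, and only denominators up to a power of $\log T$ are left to the theory of primes in short intervals.

The next statement shows the scope of condition \eqref{hyp}.
\begin{corollary}\label{cor}
\begin{enumerate}
\item For all sufficiently large $d$, the conclusions of Theorems \ref{main} and \ref{chowla} hold for every bounded integral Kleinian packing in $\R^d$ with a tangent pair.
\item For every $d\ge3$ there are bounded integral Kleinian packings in $\R^d$ with $\pi_2^{\cP}(T)\sim cT^\delta/(\log T)^2$, $c>0$.
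\end{enumerate}
\end{corollary}

We have not optimized $c_0$, which is very small. The Apollonian sphere packing studied in \cite{Kim} has $\delta\approx2.474$ and is not covered. The method needs $\delta>2$, so it says nothing about circle packings.

{\bf Organization of the paper}: Section \ref{pre} collects geometric preliminaries. Section \ref{digression} proves the second moment estimate, and Section \ref{unitary} draws congruence counts from known spectral gaps. The bilinear estimate is proved in Section \ref{equid} and transferred to the orbit in Section \ref{counting}. The last section deduces the results stated above.

\section{Preliminaries}\label{pre}
Let $V=\R^{d+1,1}$, with Lorentz form $\langle\,,\rangle$ and Euclidean norm $|\cdot|$. We abbreviate
$$u\cdot w=-\langle u,w\rangle.$$
We use the hyperboloid model of $H^{d+1}$ with origin $o=(0,\dots,0,1)$, and set $G=SO(d+1,1)^\circ$ and $\|g\|=e^{\dist(o,go)}$. The singular values of $g$ are $\|g\|,1,\dots,1,\|g\|^{-1}$. A ball corresponds to a vector $w$ with $\langle w,w\rangle=1$. Its curvature is $v_0\cdot w$, where $v_0$ is a fixed vector of the future light cone representing $\infty$. Two balls of $\cP$ touch when $\langle w_1,w_2\rangle=-1$, and then $p=w_1+w_2$ lies on the future light cone and represents the point of contact.

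The group $\Gamma$ is Zariski dense, since its limit set lies in no proper subsphere. Let $M$ be the $\Z$-span of the vectors of the balls. By integrality $\Gamma v_0$ lies in the dual $M^*$. Both $M$ and $\Gamma v_0$ span $V$, so $M$ is a lattice. The $\Gamma$-invariant form is unique up to scale and takes the value $1$ on $M$, so it is rational on $M$ (compare \cite{KK}). Put $\Lambda=G\cap GL(M)$, and let $\Lambda(q)$ be its principal congruence subgroups.

Passing to a subgroup of finite index, we assume that $\Gamma\subset\Lambda$ is torsion-free, and set $\Gamma(q)=\Gamma\cap\Lambda(q)$. As $\infty$ is not a limit point, $v_0$ has trivial stabilizer and $|\gamma v_0|\asymp\|\gamma\|$. There are $\ll Z^\delta$ elements with $\|\gamma\|\le Z$, and $\ll Z^\delta$ balls of curvature at most $Z$ \cite{Rob,OS}.

\begin{lemma}\label{orbits}
The ordered tangent pairs form finitely many $\Gamma$-orbits. If $\cW=\Gamma w^0$ is one of them, each $w\in\cW$ can be written as $\gamma_ww^0$ with $\|\gamma_w\|\asymp|p|\asymp v_0\cdot p$. The point $\gamma_wo$ is within $O(1)$ of the ray from $o$ to $p$.
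\end{lemma}
\begin{proof}
Let $p_0$ be the contact point of $w^0$. Along a ray to $p_0$, two boundary hyperplanes of the convex hull come arbitrarily close together. This cannot happen in a compact set, so $p_0$ is not conical. Hence it is a bounded parabolic point, and these form finitely many orbits \cite{Bow}.

Send $p_0$ to infinity. The two spheres become parallel planes, and the stabilizer $\Gamma_0$ of $w^0$ acts cocompactly on every slab parallel to them. If $w=\gamma w^0$, then $\gamma^{-1}o$ lies over a fixed such slab, at height $\asymp|p|^{-1}$. Moving it over a compact set by $\Gamma_0$ gives $\gamma_w$. Finally, the angle between $v_0$ and $p$ is bounded below.
\end{proof}

By strong approximation \cite{MVW} we may shrink $\Gamma$ once more, and choose $q_0$, so that $\Gamma\subset\Lambda(q_0)$ and $\Gamma$ maps onto $\prod_{\ell\mid q}\Omega(\mathbb F_\ell)$ for every square-free $q$ coprime to $q_0$. Here $\Omega$ is the spinor kernel. We include in $q_0$ the small primes, and those modulo which the form degenerates, $v_0$ vanishes, or a tangent pair becomes dependent.

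Fix an orbit $\cW$. For $w\in\cW$ let $W=\R w_1+\R w_2$ and $U_w=W^\perp\cap M^*$. We can write
\begin{equation}\label{et}
w_1=e+tp,\qquad w_2=-e+(1-t)p,
\end{equation}
where $t\in\R$ and $e$ is a unit vector with last coordinate $0$, orthogonal to $p$. Thus $W\cap M$ has covolume $\asymp|p|$, and so does the rank $d$ lattice $U_w$. In particular, for $R\ge1$,
\begin{equation}\label{Ucount}
\#\{u\in U_w:|u|\le R\}\ll R^d/|p|+R^{d-1}.
\end{equation}
The same holds for every plane in $\Lambda W_0$, where $W_0$ is the plane of $w^0$.

Distinct points of $\Lambda v_0$, or of $\Lambda p_0$, are not proportional, so their product is $\gg1$. Those of norm at most $Z$ therefore have directions $\gg1/Z$ apart, and there are $\ll Z^d$ of them.

Call $\gamma\in\Gamma$ \emph{$L$-good} if the segment $[o,\gamma o]$ stays within $\log L$ of $\Gamma o$.
\begin{lemma}\label{prune}
Assume \eqref{hyp}, and let $2\le L\le T$.
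\begin{enumerate}
\item There are $\ll T^\delta L^{-1/2}$ tangent pairs with $b_1\le T/L$ and $b_2\le T$.
\item All but $O(T^\delta L^{-1}\log T)$ elements with $\|\gamma\|\le T$ are $L$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By disjointness, a sphere of curvature $b$ touches $\ll(T/|b|)^{d-1}$ spheres of curvature at most $T$. Summing gives $\ll T^\delta L^{d-1-\delta}$.

(2) The convex core is compact outside the cusps, so a bad segment spends time at least $2\log L-O(1)$ in one horoball. Cutting at the entry and exit gives $\gamma=\gamma_1\pi\gamma_2$, with $\|\gamma_1\|\|\pi\|\|\gamma_2\|\ll T$, $\|\pi\|\gg L^2$, and $\pi$ in one of finitely many cusp groups. A cusp group has $\ll Z^{d/2}$ elements of norm at most $Z$. Now sum $Z^{d/2}(T/Z)^\delta\log T$ over dyadic $Z\gg L^2$.
\end{proof}

\section{Digression to a lattice point problem}\label{digression}
Each plane $W\in\Lambda W_0$ contains a unique $p\in\Lambda p_0$. Each $p$ lies in $O(1)$ of these planes, because its stabilizer acts on $p^\perp/\R p$ through a finite group. Let $r_Y(u)$ be the number of such planes which are orthogonal to $u$ and have $|p|\le Y$.

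\begin{proposition}\label{second}
For $1\le R\le Y$,
$$\sum_{u\in M^*,\ 0<|u|\le R}r_Y(u)^2\ll Y^{2d-2+o(1)}R^{d-2}.$$
\end{proposition}

Let $\ff(m)$ denote the largest integer whose square divides $m$.
\begin{lemma}\label{elem}
\begin{enumerate}
\item $\sum_{m\le Z}\ff(m)\gcd(m,N)\ll Z(ZN)^{o(1)}\ff(N)$.
\item Let $E$ be a fixed diagonal positive integral form in $r\ge2$ variables. Let $\beta=j\beta_0$ with $j\ge1$ and $\beta_0\in\Z^r$ primitive. For any $a$, the number of $y$ mod $m$ with $E(y)\equiv a$ and $E(\beta,y)\equiv0$ is
$$\ll m^{r-2+o(1)}\ff(m)\gcd(m,j)$$
if $r\ge3$. For $r=2$ this holds with an extra factor $\gcd(m,E(\beta_0))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The sum is at most
$$\sum_{i\mid N}\sum_{a\le Z}\frac{aiZ}{\operatorname{lcm}(a^2,i)}=Z\sum_{i\mid N}\sum_{a\le Z}\frac{\gcd(a^2,i)}a,$$
and $\gcd(a^2,i)=l$ forces $l/\ff(l)$ to divide $a$.

(2) A quadratic congruence with leading coefficient $A$ has at most $2^{\omega(m)}\ff(m)\gcd(m,A)$ roots. To see this, translate it to $x(Ax+B)\equiv0$ and compare valuations.

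The linear congruence defines a group of order $\ll m^{r-1}\gcd(m,j)$, which contains every integer vector $b$ with $E(\beta,b)=0$. We apply the root bound on each line $y+xb$, where $A=E(b)$. If $r=2$, we can take $E(b)$ to be a fixed multiple of $E(\beta_0)$. If $r\ge3$, the vectors $b$ form a primitive sublattice of rank $r-1>r/2$. The gcd of the values $E(b)$ then divides $\det(2E)$, and the Chinese remainder theorem gives $b$ with $\gcd(m,E(b))\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
We count triples $(W,W',u)$ with $u$ orthogonal to both planes. By \eqref{Ucount}, those with $p=p'$ contribute $\ll Y^{d-1}R^d+Y^dR^{d-1}$, which is acceptable since $d\ge3$. Assume from now on that $p\ne p'$.

({\bf Step I; Coordinates}) Choose coordinates $(s,z,c)\in\Q\times\Q^d\times\Q$ in which $M+M^*\subset\Z^n$, the form is a positive multiple of
$$E(z)-2sc,\qquad E(z)=\textstyle\sum a_iz_i^2,\quad a_i\in\Z_{>0},$$
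and $W_0=\{s=z_1=\dots=z_{d-1}=0\}$. Every $\Lambda$-orbit of pairs of planes has a representative $(W_0,W')$. Take a basis
$$x=(0,\rho,c),\qquad x'=(m,y,c'),\qquad m\ge1,$$
of $W'\cap\Z^n$. On this lattice $E(z)-2sc$ equals $k\lambda^2$, where $\lambda$ is a primitive integral linear form. The positive integer $k$ is bounded, because $W'\cap M$ contains a unit vector. Put $h=\lambda(x)$ and $h'=\lambda(x')$. As $x$ is not null, we may assume $0\le h'<h$. Then
\begin{equation}\label{gram}
E(\rho)=kh^2,\qquad E(y)-2mc'=kh'^2,\qquad E(\rho,y)-mc=khh'.
\end{equation}
For $\tau$ in a sublattice of finite index in $\Z^d$, the unipotent map with $z\mapsto z+s\tau$ lies in $\Lambda$ and preserves $W_0$. So the data $(k,m,h,h',\rho,y\bmod m)$ determine the orbit up to $O(1)$ choices.

The vector $p'$ is an integer multiple of $hx'-h'x$, so $p_0\cdot p'\gg mh$. The points $\xi\in H^{d+1}$ with $\xi\cdot p_0\ll Y$ and $\xi\cdot p'\ll Y$ form an intersection of two horoballs. It is empty unless $mh\ll Y^2$, and its volume is
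$$\ll\int_{a\gg1/Y}\Big(\frac{Ya}{mh}\Big)^{d/2}\frac{da}{a^{d+1}}\ll\Big(\frac{Y^2}{mh}\Big)^{d/2}.$$
This bounds the number of points of $\Lambda o$ in it, and hence the number of pairs in the orbit with $|p|,|p'|\le Y$.

In the normalized position $u=(0,\beta,c'')$ with $\beta_d=0$, and
\begin{equation}\label{perp}
E(\beta,\rho)=0,\qquad E(\beta,y)=mc''.
\end{equation}
Thus $\beta$ is nonzero and determines $u$. By invariance of the form, $|\beta|\ll R$. It remains to sum $(Y^2/mh)^{d/2}$ over the data and over $\beta=j\beta_0$. Write $\rho=(\rho',\rho_d)$. We suppress factors $Y^{o(1)}$.

({\bf Step II; The case $\rho'\neq0$}) Let $m\asymp Z_1$ and $h\asymp Z_2$. There are $\ll Z_2$ values of $h'$. For given $\beta$ and $h'$, Lemma \ref{elem} with $r=d$ leaves $\ll Z_1^{d-1}\ff(j)$ pairs $(m,y)$. The equation $kh^2-a_d\rho_d^2=E(\rho')\ne0$ has $Y^{o(1)}$ solutions $(h,\rho_d)$ in our range.

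For given $j$, the number of orthogonal pairs of nonzero vectors $\rho',\beta_0\in\Z^{d-1}$ is $\ll(Z_2R/j)^{d-2}$. This is clear when their supports are disjoint. Otherwise choose a coordinate where both are nonzero, fix the others, and use the divisor bound. Since $\sum_{j\ll R}\ff(j)/j\ll Y^{o(1)}$, the contribution is
$$\ll\Big(\frac{Y^2}{Z_1Z_2}\Big)^{d/2}(Z_1Z_2)^{d-1}R^{d-2}\ll Y^{2d-2}R^{d-2}.$$

({\bf Step III; The case $\rho'=0$}) Now $\rho_d/h$ lies in a fixed finite set of nonzero rationals. Since $\gcd(\rho_d,c)=1$, the last equation of \eqref{gram} shows that $h$ divides a fixed multiple of $m$. It also leaves $\ll h$ values of $y_d$ for each of the $h$ values of $h'$. We count $(y_1,\dots,y_{d-1})$ by Lemma \ref{elem}(2) with $r=d-1$. As $h\ll m\ll Y^2$,
$$\Big(\frac{Y^2}{mh}\Big)^{d/2}h^2m^{d-3}\ll\frac{Y^{2d-3}}m.$$
By Lemma \ref{elem}(1) and $\gcd(m,j)\le j$, each $\beta$ contributes $\ll Y^{2d-3}j$ if $d\ge4$, and $\ll Y^3j\,\ff(E(\beta_0))=Y^3\ff(E(\beta))$ if $d=3$. The sum over $\beta$ is $\ll Y^{2d-3}R^{d-1}$ in both cases; for $d=3$ we use that $E(\beta)$ takes each value $Y^{o(1)}$ times. Since $R\le Y$, this finishes the proof.
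\end{proof}

\section{Unitary representations and congruence counting}\label{unitary}
Parametrize the spherical complementary series by $s\in(d/2,d]$, with Laplace eigenvalue $s(d-s)$. The non-spherical ones have parameter at most $d-1$. Suppose that $s\ge d-1$, and that a unitary representation weakly contains no spherical representation of parameter greater than $s$. Then its smooth vectors satisfy
\begin{equation}\label{decay}
|(g\phi,\phi')|\ll\|g\|^{s-d+o(1)}S(\phi)S(\phi'),
\end{equation}
where $S$ is a Sobolev norm of order at most $n^2$ \cite{Sha,MO,KKS}. We use this in two cases.
\begin{enumerate}
\item[(a)] On the complement of the constants in $L^2(\Lambda(q)\backslash G)$ one can take $s=d-\frac12$, for all $q$ \cite{EGM,BS}.
\item[(b)] On the complement of $L^2(\Gamma\backslash G)$ in $L^2(\Gamma(q)\backslash G)$ one can take a fixed $s<\delta$, for all square-free $q$ coprime to $q_0$ \cite{SV,BGS,Kim,MO}.
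\end{enumerate}
Let $\cO_\epsilon$ be a symmetric $\epsilon$-neighborhood of the identity in $G$.

\begin{lemma}\label{cong}
\begin{enumerate}
\item Let $\mathcal D\subset\{g:\|g\|\le Z\}$, and let $\Sigma\subset\Lambda/\Lambda(q)$ have density $\sigma$. The number of elements of $\Lambda\cap\mathcal D$ reducing into $\Sigma$ is
$$\ll\sigma\vol(\cO_\epsilon\mathcal D\cO_\epsilon)+(q/\epsilon)^{C_1n^2}Z^{d-1/3}.$$
\item There is $\tau>0$ such that, for $\Phi$ Lipschitz with compact support on the light cone, $q$ as in (b), and $\gamma_0\in\Gamma$,
$$\sum_{\gamma\in\Gamma(q)\gamma_0}\Phi(\gamma v_0/T)=\frac1{[\Gamma:\Gamma(q)]}\sum_{\gamma\in\Gamma}\Phi(\gamma v_0/T)+O_\Phi(T^{\delta-\tau}).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi\ge0$ be a smooth bump of integral $1$ on $\cO_\epsilon$, and put $F_\epsilon(g)=\iint F(h_1^{-1}gh_2)\phi(h_1)\phi(h_2)\,dh_1dh_2$. For a discrete group $\Gamma'$, unfolding gives
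$$\sum_{\gamma\in\Gamma'\gamma_0}F_\epsilon(\gamma)=\int_GF(g)\,(g\phi_{\gamma_0},\phi_1)\,dg,\qquad\phi_{\gamma_0}(x)=\sum_{\gamma\in\Gamma'}\phi(\gamma_0^{-1}\gamma x).$$
For (1), let $F$ be the indicator of $\cO_\epsilon\mathcal D\cO_\epsilon$, so that $F_\epsilon=1$ on $\mathcal D$. Split off the constants, use \eqref{decay}, and sum over at most $q^{n^2}$ cosets.

For (2), let $F(g)=\Phi(gv_0/T)$ when $\|g\|\le CT$ and $0$ otherwise, with $C$ large. Smoothing changes the sums by $O(\epsilon T^\delta)$. The component in $L^2(\Gamma\backslash G)$ gives the main term, and the rest is $\ll\epsilon^{-O(1)}T^{s+o(1)}$. Take $\epsilon$ to be a small negative power of $T$.
\end{proof}

\begin{lemma}\label{orbit}
If $y\in M$ or $y\in M^*$, and the content of $y$ has bounded gcd with $q$, then the $\Lambda$-orbit of $y$ mod $q$ has $\gg q^{n-1-o(1)}$ elements.
\end{lemma}
\begin{proof}
Dividing by the gcd, we may assume $y$ primitive mod $q$. By strong approximation, the closure of $\Lambda$ contains a product of open subgroups, almost all equal to the spinor kernel. At those primes Witt's theorem shows that the orbit mod $\ell^a$ consists of all primitive vectors of the same norm. There are at least $\frac12\ell^{a(n-1)}$ of them. At each of the finitely many other primes, the orbit map has rank $n-1$ on the compact set of primitive vectors, so the orbit has $\gg_\ell\ell^{a(n-1)}$ elements.
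\end{proof}

\section{Equidistribution}\label{equid}
Put $\varepsilon_0=c_0d^{-4}$, $\varepsilon=d-\delta<\varepsilon_0$ and $\eta=2\varepsilon_0$. Let $L$ be a fixed power of $\log T$, with $L\ge\log T$, and define
$$X_0Y_0=T,\qquad Y_0=X_0^{1-\eta},\qquad X=LX_0,\qquad Y=LY_0.$$
Let $\cA$ be the set of $v=\gamma v_0$ with $\gamma$ $L$-good and $X/L^2\le|v|\le X$. Let $\cB$ be the set of $w\in\cW$ such that
\begin{itemize}
\item $\gamma_w$ is $L$-good and $Y/L^2\le|p|\le Y$;
\item $1/L\le t\le1-1/L$ in \eqref{et};
\item $U_w$ has a basis of vectors of length at most $X^{9/10}$.
\end{itemize}
Thus $|\cA|\ll X^\delta$ and $|\cB|\ll Y^\delta$. In this section $A\lesssim B$ means $A\ll L^{O(1)}B$, where the exponent depends only on $d$.

For a bounded function $\alpha$ on $\cA$ and $\xi\in V/M$, put $\widehat\alpha(\xi)=\sum_v\alpha_v\ee(v\cdot\xi)$. For $\theta\in\R^2/\Z^2$, put $\theta w=\theta_1w_1+\theta_2w_2$. The major arcs are
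$$\fM(H)=\{b/q+\zeta:\ b\in M,\ q\le H,\ |\zeta|\le H/X\}\subset V/M.$$
Pairing with a short basis of $U_w$ shows that, for $w\in\cB$ and $q|\zeta|\le X^{-19/20}$,
\begin{equation}\label{rational}
b/q+\zeta\in W+M\quad\Longrightarrow\quad b\in(W\cap M)+qM\ \text{ and }\ \zeta\in W.
\end{equation}

\begin{proposition}\label{variance}
If $H$ is any fixed positive power of $\log T$ and $|\alpha|\le1$, then
$$\sum_{w\in\cB}\int_{\theta w\notin\fM(2H)}|\widehat\alpha(\theta w)|^2d\theta\lesssim X^{2\delta-2}Y^{\delta-1}H^{-1/5}.$$
\end{proposition}

\begin{proof}
Normalize $M$ to have covolume one. Take an even Schwartz function $\psi$ with $\psi\ge1$ on the unit ball and with $\widehat\psi\ge0$ supported in the unit ball. Let
$$\Pi_w(\xi)=\int_{\R^2/\Z^2}\sum_{z\in M}X^n\widehat\psi(X(\xi-\theta w+z))\,d\theta=\sum_{u\in U_w}\psi(u/X)\ee(u\cdot\xi),$$
and $\Pi=\sum_{w\in\cB}\Pi_w$. The function $\Pi_w$ is supported within $1/X$ of $W+M$, and \eqref{Ucount} gives
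\begin{equation}\label{height}0\le\Pi_w\lesssim X^d/Y.\end{equation}
Write $\alpha_v=\alpha'_v\psi(v/X)$, so that $\widehat\alpha$ is a convolution, and apply Cauchy--Schwarz. After renaming $\alpha'$ as $\alpha$, it suffices to bound
$$\int_{\xi\notin\fM(H)}|\widehat\alpha(\xi)|^2\,\Pi(\xi)\,d\xi.$$
Let $C_2=3C_1+3$ and $\kappa=1/(4C_2n^2)$. We treat the complement of $\fM(X^\kappa)$ in Steps I and II, and the rest in Step III.

({\bf Step I; A pointwise bound}) We claim that, with $\kappa_1=\kappa/2n$,
\begin{equation}\label{sup}
\Pi(\xi)\ll X^{2d-1+\eta-\kappa_1+o(1)}\qquad(\xi\notin\fM(X^\kappa)).
\end{equation}
By Minkowski's theorem there is $R\asymp X^{1/d}$ such that every $U_w$ has a nonzero vector of length at most $R$. If $\Pi_w(\xi)\ne0$, this vector lies in
$$\mathcal S=\{u\in M^*:0<|u|\le R,\ \dist(u\cdot\xi,\Z)\le R/X\}.$$
Write $|\mathcal S|=\sigma R^n$. By Cauchy--Schwarz and Proposition \ref{second}, the number of such $w$ is
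$$\ll\sum_{u\in\mathcal S}r_X(u)\ll\big(\sigma R^n\cdot X^{2d-2+o(1)}R^{d-2}\big)^{1/2}\ll\sigma^{1/2}X^{d+o(1)}.$$

We bound $\sigma$ by Vinogradov's familiar argument. Suppose $\sigma^2R$ is large, fix a basis of $M^*$, and let $\xi_i$ be the dual coordinates of $\xi$. Some line in the $i$th direction contains $\gg\sigma R$ points of $\mathcal S$. Two of them are $q_i\ll1/\sigma$ steps apart, so $\dist(q_i\xi_i,\Z)\le2R/X$. Some progression of step $q_i$ on this line contains $\gg\sigma^2R$ points of $\mathcal S$. Along it, $u\cdot\xi$ moves in total by $O(R^2/X)=o(1)$ modulo $1$. Therefore $\dist(q_i\xi_i,\Z)\ll1/(\sigma^2X)$, and $\xi\in\fM(O(\sigma^{-n}))$.

In all cases $\sigma\ll R^{-1/2}+X^{-\kappa/n}\ll X^{-\kappa/n}$. With \eqref{height} this proves \eqref{sup}.

({\bf Step II; Decoupling}) The theorem of Bourgain and Demeter \cite[Theorem 1.2]{BD} states that $\ell^2$ decoupling of the $\varsigma$-neighborhood of the truncated cone in $\R^n$, into sectors of aperture $\varsigma^{1/2}$, holds in $L^{2n/(n-2)}$ with constant $\varsigma^{-o(1)}$. Split $\cA$ dyadically by norm, rescale, and take $\varsigma\asymp X^{-2}$. Each sector contains $O(1)$ points of $\cA$, as their directions are $\gg1/X$ apart. Using the periodicity of $\widehat\alpha$, as in \cite[Section 2]{BD}, we obtain
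$$\|\widehat\alpha\|_{L^{2n/d}(V/M)}^2\ll X^{\delta+o(1)}.$$

The mean of $\Pi$ is $\psi(0)|\cB|$. By Parseval it contributes
$$\ll X^\delta Y^\delta\lesssim X^{2\delta-2}Y^{\delta-1}X^{-\varepsilon_0},$$
because $\delta-2\ge1-\varepsilon_0$ and $Y\lesssim X^{1-2\varepsilon_0}$. Let $\Pi_+$ be the positive part of $\Pi-\psi(0)|\cB|$, restricted to the complement of $\fM(X^\kappa)$. Proposition \ref{second}, applied with both parameters equal to $2^iX$ for $i\ge0$, gives
$$\|\Pi_+\|_2^2\ll\sum_{u\ne0}\psi(u/X)^2r_X(u)^2\ll X^{3d-4+o(1)}.$$
Interpolating with \eqref{sup}, we find
$$\|\Pi_+\|_{n/2}\le\big(\|\Pi_+\|_2^2\,\|\Pi_+\|_\infty^{(d-2)/2}\big)^{2/n}\ll X^{2d-3-(\kappa_1-\eta)(d-2)/n+o(1)}.$$
Since $\kappa_1=1/(8C_2n^3)$, we can choose $c_0$ so that $\kappa_1\ge20d\varepsilon_0$ for all $d$. Also $(d-2)/n\ge1/5$. By H\"older's inequality, $\int|\widehat\alpha|^2\Pi_+$ is then at most $X^{2\delta-2}Y^{\delta-1}$ times
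$$X^{2\varepsilon+\eta(\delta-1)-(\kappa_1-\eta)/5+o(1)}\ll X^{-\varepsilon_0}.$$

({\bf Step III; Intermediate arcs}) Cover $\fM(X^\kappa)\setminus\fM(H)$ by the sets $\fM_{Q,K}$ of points $b/q+\zeta$ with $b$ primitive mod $q$, $q\asymp Q$ and $1+X|\zeta|\asymp K$. Here $Q,K\ll X^\kappa$ are dyadic and $QK\gg H$. Put $Z=(QK)^{C_2n^2}\ll X^{1/2}$.

Cut a good segment at distance $\log Z$ from $o$. This writes each $v\in\cA$ as $gv'$ and each $w\in\cB$ as $gw'$, with $g\in\Gamma$ and $\|g\|\le LZ$. Here $v'$ ranges over $\lesssim(X/Z)^\delta$ vectors of size $\ll LX/Z$, and $w'$ over $\lesssim(Y/Z)^\delta$ pairs with $|p'|\ll LY/Z$. We fix $v'$ or $w'$, let $g$ range over all of $\Lambda$, and apply Lemma \ref{cong}(1) with $\epsilon=1/(KL^5)$. Its error term is $\lesssim Z^d(QK)^{-n}$, which is negligible below. Only the factor $Z^{d-\delta}=Z^\varepsilon$ is lost.

First fix $v_1\in\cA$, and count the $v\in\cA$ with $v\equiv v_1$ mod $q$ and $|v-v_1|\le X/K$. By Lemma \ref{orbit} the congruence has density $\ll Q^{1-n+o(1)}$. Thickening moves $gv'$ by $O(X/K)$. In Iwasawa coordinates adapted to $v'$, with $a=|gv'|/|v'|$ and $x\in\R^d$ the unipotent coordinate, Haar measure is $a^{d-1}da\,dx\,dk$ and $\|g\|\gg a(1+|x|^2)$. So the thickened set has volume $\lesssim Z^dK^{1-n}$, and the count is
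$$\lesssim X^\delta Z^\varepsilon(QK)^{1-n+o(1)}.$$
Majorize the range of $\zeta$ by a nonnegative function whose Fourier transform is supported in the ball of radius $X/K$, and sum over all $b$ mod $q$. Orthogonality gives
\begin{equation}\label{mass}
\int_{\fM_{Q,K}}|\widehat\alpha|^2\lesssim Q\Big(\frac{QK}X\Big)^nX^{2\delta}Z^\varepsilon(QK)^{1-n+o(1)}=X^{2\delta-n}Z^\varepsilon Q(QK)^{1+o(1)}.
\end{equation}

Next fix $\xi=b/q+\zeta\in\fM_{Q,K}$, and count the $w=gw'$ with $\Pi_w(\xi)\ne0$. By \eqref{rational}, $g^{-1}b$ lies in $W'\cap M$ mod $q$, and $\zeta$ is within $1/X$ of $gW'$. On $W'\cap M$ the form is a fixed multiple of a square, so $\ll q^{3/2+o(1)}$ of its residues have the same norm as $b$. By Lemma \ref{orbit}, the first condition has density $\ll Q^{1/2-d+o(1)}$.

The bivector of $gW'$ has size $\gg Y/L^2$, and $g$ has norm $\|g\|$ on bivectors. Hence thickening turns $gW'$ by an angle $O(1/K)$. For large $K$, the second condition puts the spatial part of $\zeta$ within angle $O(1/K)$ of the projection of $gW'$ to $\R^{d+1}$. A random rotation of a $2$-plane has this property with probability $\ll K^{1-d}$. So the thickened set has volume $\lesssim Z^dK^{1-d}$. With \eqref{height} we get
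$$\Pi(\xi)\lesssim X^dY^{\delta-1}Z^\varepsilon Q^{1/2-d+o(1)}K^{1-d}.$$
Multiplying by \eqref{mass} and using $d\ge3$,
$$\int_{\fM_{Q,K}}|\widehat\alpha|^2\Pi\lesssim X^{2\delta-2}Y^{\delta-1}Z^{2\varepsilon}(QK)^{-1/2+o(1)}.$$
For small $c_0$ we have $Z^{2\varepsilon}\le(QK)^{1/4}$. Summing over $Q$ and $K$ completes the proof.
\end{proof}

Let $\Delta=\lfloor T^{2/5}\rfloor$. A function $f=f_T$ supported on $[1,T]$, with $|f|\ll\log T$, is called \emph{uniform} if for every $J$, all $q\le(\log T)^J$ and all $a$,
$$\sum_{x\in\Z}\Big|\sum_{\substack{x<b\le x+\Delta\\ b\equiv a\,(q)}}f(b)\Big|\ll_JT\Delta(\log T)^{-J}.$$
Restriction to an interval preserves this property. Until the end of Section \ref{counting}, let $F(b_1,b_2)=f_1(b_1)f_2(b_2)$, where $f_1$ is uniform and $f_2$ is any function on $[1,T]$ with $|f_2|\ll\log T$. Write $v\cdot w=(v\cdot w_1,v\cdot w_2)$.

\begin{proposition}\label{bilinear}
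For $|\alpha|\le1$ and every $J$,
$$\sum_{w\in\cB}\Big|\sum_{v\in\cA}\alpha_vF(v\cdot w)\Big|\ll T^\delta(\log T)^{-J}.$$
\end{proposition}
\begin{proof}
By \eqref{et}, the point $v\cdot w$ lies in the strip $|(1-t)b_1-tb_2|\le X$. Every row and column of this strip has $\ll LX$ points. Let $F_w$ be the restriction of $F$ to the strip, so that $\|F_w\|_2^2\lesssim X^2Y$. The inner sum equals
$$\int\widehat F_w(\theta)\,\widehat\alpha(\theta w)\,d\theta,\qquad\widehat F_w(\theta)=\sum_bF_w(b)\ee(-\theta_1b_1-\theta_2b_2).$$
By Cauchy--Schwarz and Proposition \ref{variance}, the ranges $\theta w\notin\fM(2H)$ contribute $\lesssim T^\delta H^{-1/10}$ in total. Fix $H$ to be a power of $\log T$ for which this is acceptable.

Suppose that $\theta w\in\fM(2H)$. The index of $\Z w_1+\Z w_2$ in $W\cap M$ is constant on $\cW$. So \eqref{rational} gives $\theta=a/q+\beta$ with $q\ll H$ and $|\beta w|\ll H/X$. By \eqref{et}, such $\theta$ form a set of measure $\lesssim H^5/(XT)$, and $|\beta|\ll H/X$.

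Since $X\ge T^{1/2}$, the phase $\ee(\beta_1b_1)$ is constant on intervals of length $\Delta$ up to $O(T^{-1/20})$. For each $b_2$, write the sum over $b_1$ as an average of sums over such intervals, and split these into classes mod $q$. Each interval occurs for $\ll LX$ values of $b_2$. Uniformity now gives $\widehat F_w(\theta)\ll XT(\log T)^{-J'}$ for every $J'$, and the trivial bound $|\widehat\alpha|\ll X^\delta$ finishes the proof.
\end{proof}

\section{Orbital counting on the light cone}\label{counting}
\begin{theorem}\label{orbital}
For $F$ as above and every $J$,
$$\sum_{w\in\cW}F(v_0\cdot w)\ll T^\delta(\log T)^{-J}.$$
\end{theorem}
\begin{proof}
Let $L_1,L_2,L$ be powers of $\log T$, with exponents chosen successively large. By Lemma \ref{prune}(1) we may restrict $f_1$ and $f_2$ to $[T/L_1,T]$.

For null vectors with $v\cdot p>0$, consider the point
$$x(v,p)=\frac v{X_0}+\frac{X_0\,p}{2\,v\cdot p}\in H^{d+1}$$
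on the geodesic joining them. It depends $G$-equivariantly on $(v,p)$. If $F(v_0\cdot w)\ne0$, then $|p|\gg T/L_1$, and $x(v_0,p)$ lies within $O(1)$ of the ray from $o$ to $p$, at distance $\log X_0+O(1)$ from $o$. By Lemma \ref{orbits} it is within a constant $C$ of $[o,\gamma_wo]$.

Let $0\le\chi_0\le1$ be a $1$-Lipschitz function on $H^{d+1}$, equal to $1$ within $\log L_1+C$ of $o$ and to $0$ beyond $\log L_1+C+1$. Put
$$\chi(x)=\frac{\chi_0(x)}{\max\big(1,\sum_{\gamma\in\Gamma}\chi_0(\gamma x)\big)}.$$
Its Lipschitz constant is $L_1^{O(1)}$. The sum $\sum_\gamma\chi(\gamma x(v_0,p))$ lies in $[0,1]$, and equals $1$ when $\gamma_w$ is $L_1$-good. Insert this sum and unfold. By Lemma \ref{prune}(2), up to an acceptable error we obtain
$$\sum_{v\in\Gamma v_0}\sum_{w\in\cW}\chi(x(v,p))F(v\cdot w).$$

The support of $\chi$ lets us restrict to $|v|\ll L_1X_0$ and $|p|\ll L_1Y_0$, which leaves $L_1^{O(1)}T^\delta$ terms. In this range, $F(v\cdot w)\ne0$ implies
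$$|v|\gg X_0/L_1^2,\qquad|p|\gg Y_0/L_1^2,\qquad\min(t,1-t)\gg1/L_1.$$
Divide the range of $v$ into cubes of side $X_0/L_2$. For fixed $w$, the factor $\chi(x(v,p))$ varies by $\ll L_1^{O(1)}/L_2$ over the relevant $v$ in one cube, so we may replace it by a constant.

Next we discard the terms with $v\notin\cA$ or $w\notin\cB$. Lemma \ref{prune}(2) handles the elements which are not $L$-good. If $U_w$ has no basis of length at most $X^{9/10}$, then Minkowski's second theorem gives it a nonzero vector of length at most $R\asymp X^{1/(10(d-1))}$. By Cauchy--Schwarz and Proposition \ref{second}, the number of such $w$ is
$$\ll X^{d-1+o(1)}R^d\ll X^{d-4/5}\ll Y_0^\delta X^{-1/2},$$
so these are negligible too. Finally, apply Proposition \ref{bilinear} to each of the $L_2^{O(1)}$ cubes.
\end{proof}

\section{Application to sphere packings}
\subsection{Asymptotic growth of the number of kissing primes}
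Let $\vartheta(b)$ be $\log b$ for $b$ prime and $0$ otherwise. With $z=\exp((\log T)^{1/10})$, put
$$\vartheta^\sharp(b)=\frac{P(z)}{\varphi(P(z))}\,1_{\gcd(b,P(z))=1}.$$
We need the fact that \emph{the restrictions of $\mu$ and of $\vartheta-\vartheta^\sharp$ to $[1,T]$ are uniform}. This is the Siegel--Walfisz theorem in almost all intervals of length $T^{2/5}$, a classical consequence of zero density estimates (compare \cite{Ram}), together with the fundamental lemma of the sieve for $\vartheta^\sharp$. A much more general statement is \cite[Theorem 1.1]{MRSTT}. Theorem \ref{chowla} now follows by summing Theorem \ref{orbital} over the finitely many orbits.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\cW=\Gamma w^0$, and let $\cW_T$ be the set of its pairs with $T/2<\max(b_1,b_2)\le T$. The $O(T^{d-1})$ pairs containing the outer sphere can be ignored. Theorem \ref{orbital}, applied to $\cW$ and to the reversed orbit, gives
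\begin{equation}\label{model}
\sum_{\cW_T}\vartheta(b_1)\vartheta(b_2)=\sum_{\cW_T}\vartheta^\sharp(b_1)\vartheta^\sharp(b_2)+o(T^\delta).
\end{equation}

With $p_0$ at infinity, the points represented by $\Gamma v_0$ lie in a closed slab on which $\Gamma_0$ acts cocompactly. Choose a Lipschitz function $\omega\ge0$ of the direction of $v$, vanishing near $p_0$, whose $\Gamma_0$-translates sum to $1$ on this slab. For any finitely supported $F$,
$$\sum_{w\in\cW}F(v_0\cdot w)=\sum_{v\in\Gamma v_0}\omega(v)F(v\cdot w^0).$$
By \cite{Rob,OS}, the counting measure of $T^{-1}\Gamma v_0$, divided by $T^\delta$, converges vaguely on the light cone to a positive multiple of $r^{\delta-1}dr\,d\nu$. Here $\nu$ is the Patterson--Sullivan measure, and $\nu(\omega)>0$. Hence $|\cW_T|\sim c_{\cW}T^\delta$ with $c_{\cW}>0$. Moreover the weight defining $\cW_T$ lies between two compactly supported Lipschitz weights $\Phi(v/T)\ge0$ whose limiting masses are arbitrarily close.

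We sieve $b_1b_2$ with such a weight. For $\ell\nmid q_0$, the group $\Gamma$ is transitive on the nonzero null vectors mod $\ell$. The proportion of them lying on one of the two hyperplanes $v\cdot w_i^0=0$ is
$$\varrho(\ell)=2/\ell+O(\ell^{-2})<1.$$
These densities are multiplicative by the choice of $q_0$, and Lemma \ref{cong}(2) gives a positive power of $T$ as level of distribution. Modulo $q_0$ the curvatures are constant on $\cW$. By the fundamental lemma \cite[Chapter 6]{FI}, the right side of \eqref{model} is $(\fS_{\cW}+o(1))|\cW_T|$, where
$$\fS_{\cW}=1_{\gcd(b_1b_2,q_0)=1}\Big(\frac{q_0}{\varphi(q_0)}\Big)^2\prod_{\ell\nmid q_0}\frac{1-\varrho(\ell)}{(1-1/\ell)^2}.$$
The product converges to a positive number.

By Lemma \ref{prune}(1) we may ignore the pairs with a curvature below $T(\log T)^{-10}$. On the remaining prime pairs, $\vartheta(b_1)\vartheta(b_2)\sim(\log T)^2$. Summing over dyadic ranges and over the orbits gives the asymptotic formula, with constant $\sum c_{\cW}\fS_{\cW}/\sum c_{\cW}$. Lemma \ref{cong}(2) with $q$ fixed shows that $\mathfrak d(q)$ exists and that this constant is $\fS_{\cP}$. It is positive exactly when some tangent pair has curvatures coprime to $q_0$, and in that case $\mathfrak d(q)>0$ for every $q$.
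\end{proof}

\subsection{Packings in high dimension}
\begin{proof}[Proof of Corollary \ref{cor}(1)]
Let $a=21/20$. We show that $d-\delta\ll a^{-d}$ with an absolute constant, which implies \eqref{hyp} for large $d$.

Let $\mathcal V(r)$ be the volume left uncovered by the outer ball and the balls of radius greater than $r$. The residual set has measure zero, so $\mathcal V(r)\ll r^{d-\delta}$. Let $r$ be small, and let $B$ be a ball of $\cP$ with radius $r'\in(r/a,r]$. Write $aB$ for its concentric dilate.

A larger ball meeting $aB$ contains a ball of radius $r'$ inside $(a+2)B$, so there are at most $(a+2)^d$ such balls. Each lies in a half-space disjoint from $B$, and so covers volume at most $(a^2-1)^{d/2}\vol B$ of $aB$. Now $(a+2)\sqrt{a^2-1}<1$, and for small $r$ the outer ball covers volume at most $\vol B$ of $aB$. Hence volume at least $(a^d-2)\vol B$ of $aB$ is counted in $\mathcal V(r)$.

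No point lies in three of the balls $aB$, because their centers are more than $2r/a>\sqrt3\,ar$ apart. Therefore
$$(a^d-2)\big(\mathcal V(r)-\mathcal V(r/a)\big)\le2\mathcal V(r).$$
Iterating gives $a^{\delta-d}\ge1-2/(a^d-2)$ for large $d$, as required.
\end{proof}

\subsection{Examples}
Integral packings with $\delta$ close to $d$ were constructed in \cite{KK}. We use a variant which has tangencies and no local obstruction.

\begin{proof}[Proof of Corollary \ref{cor}(2)]
Take the form $x_1^2+\dots+x_d^2-2yz$ on $\Z^n$, and let $\Lambda_1=G\cap GL_n(\Z)$. For a large even $q$, let $\mathcal H$ be the set of integer vectors $u$ of norm $1$ with $u\equiv e_1$ mod $q$. Any two satisfy $\langle u,u'\rangle\equiv1$ mod $q^2/2$, so their hyperplanes in $H^{d+1}$ are disjoint. The reflections in these hyperplanes permute them, so the complementary chambers are all congruent. The hyperplanes of $e_1$ and $e_1+qe_n$ are asymptotic. Hence some chamber, and so every chamber, has two asymptotic walls.

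The integer vectors of norm $1$ form finitely many $\Lambda_1$-orbits, and their stabilizers are lattices in the corresponding hyperplanes. The set $\mathcal H$ has at least $q$ disjoint $\Lambda_1$-translates. So its hyperplanes have area $\ll q^{-1}\vol(\Lambda_1(q)\backslash H^{d+1})$ in $\Lambda_1(q)\backslash H^{d+1}$. Consequently some chamber $\mathcal C$, with stabilizer $\Gamma\subset\Lambda_1(q)$, satisfies
$$\operatorname{area}(\Gamma\backslash\partial\mathcal C)\ll q^{-1}\vol(\Gamma\backslash\mathcal C).$$
The manifold $\Gamma\backslash\mathcal C$ has finite volume and totally geodesic boundary. Thus $\Gamma$ is geometrically finite, and the walls of $\mathcal C$ define a Kleinian packing \cite{KK} with a tangent pair $(w_1,w_2)$. The test function $e^{-d\dist(x,\mathcal C)}$ has Rayleigh quotient $\ll1/q$. By \cite{Sul}, $\delta(d-\delta)\ll1/q$, so \eqref{hyp} holds for large $q$.

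It remains to choose the point at infinity. One $q_0$ in Section \ref{pre} serves for all primitive null vectors $v_0\in\Z^n$. For each $\ell\mid q_0$ there is a null vector in $\Z_\ell^n$ whose products with $w_1$ and $w_2$ are units. For $\ell=2$ take $x=(1,1,0,\dots,0)$ and $y=z=1$. For odd $\ell$, a nonsingular quadric in at least five variables over $\mathbb F_\ell$ is not covered by two hyperplanes, and Hensel's lemma applies. By weak approximation on the projective quadric, some primitive null $v_0$ satisfies all these conditions and represents a point inside one of the balls. Sending it to $\infty$, with the scale in which curvatures are $v_0\cdot w$, gives a bounded integral packing with $\fS_{\cP}>0$.
\end{proof}

\end{document}
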